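\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}
\title[Multiple ergodic averages on homogeneous spaces]{Hausdorff dimensions of level sets of multiple ergodic averages on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff dimension of every level set of the multiple ergodic averages of a mixing diagonal flow on a homogeneous space of finite volume. The number of terms and the real speeds are arbitrary, and mass may escape to the cusp. In particular, the $m\times n$ matrices that are jointly singular on average at given speeds form a set of dimension $mn-\kappa\, mn/(m+n)$, where $\kappa$ is a covering density of the set of speeds.
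\end{abstract}
\maketitle

\section{Introduction}

Furstenberg's proof of Szemer\'edi's theorem \cite{Fur} brought the \emph{multiple ergodic averages}
\[
\frac1n\sum_{k=1}^n f_1(T^kx)f_2(T^{2k}x)\cdots f_\ell(T^{\ell k}x)
\]
into ergodic theory. Fan, Liao and Ma \cite{FLM} asked for the Hausdorff dimension of the set on which such an average converges to a prescribed value. For $\ell=1$ the answer is a conditional variational principle for entropy (cf. \cite{PS}). For $\ell\geq2$ the level sets are not invariant, and the model result is the following theorem on multiplicative subshifts.

\begin{theorem}[Kenyon et al. \cite{KPS}, Theorem 1.3]\label{thm:KPS}
Let $q\geq2$ be an integer and $A$ a primitive $m\times m$ matrix of zeros and ones. The sequences $(x_k)$ with $A(x_k,x_{qk})=1$ for all $k$ form a set of Hausdorff dimension $\frac{q-1}{q}\log_m\sum_it_i$, where $(t_i)$ is the positive solution of $t_i^q=\sum_jA(i,j)t_j$.
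\end{theorem}

Fan, Schmeling and Wu \cite{FSW} obtained the whole spectrum for locally constant functions along geometric progressions, and Liao and Rams \cite{LR} allowed two contraction ratios. Peres, Schmeling, Seuret and Solomyak \cite{PSSS} treated constraints on $(x_k,x_{2k},x_{3k})$. Ban, Hu, Lai and Liao \cite{BHLL} treated the affine constraints on $(x_{pk+a},x_{qk+b})$, and their paper is our starting point. Recently Ban, Lai and Wu \cite{BLW} reached constraints on $(x_k,x_{k+1},x_{2k})$. These works concern finite alphabets, and they split the time set into independent chains or into a tree of blocks.

Here we solve the problem of Fan, Liao and Ma for diagonal flows on homogeneous spaces. These spaces need not be compact and the speeds need not be integers.

Let $G$ be a connected Lie group, $\Gamma$ any lattice in $G$, and $m_X$ the invariant probability measure on $X=G/\Gamma$. Let $a_t=\exp(t\mathsf a)$ be a flow that is mixing for $m_X$, where $\operatorname{ad}\mathsf a$ is diagonalizable over $\mathbb R$ and has a positive eigenvalue. We normalize time so that the smallest positive eigenvalue is $1$. Let $\mathfrak u$ be the sum of the eigenspaces with positive eigenvalue, $U=\exp\mathfrak u$, and $Q=\operatorname{tr}(\operatorname{ad}\mathsf a|_{\mathfrak u})$. By \cite{HS}, $U$ has a right-invariant metric $\varrho$ with
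\[
\varrho(a_tua_{-t},a_tva_{-t})=e^t\varrho(u,v).
\]
Hausdorff dimension refers to $\varrho$, so that $\dim_HU=Q$. If there is only one positive eigenvalue, then $\varrho$ may be taken Euclidean. This is so for geodesic flows on real hyperbolic manifolds and for the flows of matrix Diophantine approximation.

Let $\hat X=X\cup\{\infty\}$ be the one-point compactification, with $a_t\infty=\infty$. If $X$ is compact, put $\hat X=X$ and omit all terms involving $\infty$. Fix $x_0\in X$, real speeds $1=p_1<\dots<p_\ell$, and a continuous map $F:\hat X^\ell\to\mathbb R^k$. The \emph{level sets} are
\begin{equation}\label{eq:level}
E(\alpha)=\left\{u\in U:\lim_{T\to\infty}\frac1T\int_0^TF(a_{p_1t}ux_0,\dots,a_{p_\ell t}ux_0)\,dt=\alpha\right\}.
\end{equation}
Affine times $p_it+b_i$ are included, since the translations $a_{b_i}$ can be absorbed into $F$.

Let $\Lambda$ be the multiplicative group generated by the speeds. On $\Omega=\hat X^\Lambda$ put
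\[
(\phi_t\omega)_r=a_{rt}\omega_r,\qquad(\sigma_c\omega)_r=\omega_{cr}\qquad(t\in\mathbb R,\ c,r\in\Lambda).
\]
Let $\MM$ be the compact convex set of probability measures on $\Omega$ invariant under all $\phi_t$ and $\sigma_c$. For a finite Borel partition $\PP$ of $\hat X$, write $\PP^n=\bigvee_{j=0}^{n-1}a_{-j}\PP$. For $\lambda\in\MM$ define
\begin{equation}\label{eq:hminus}
h^-(\lambda)=\sup_{\PP}\lim_{n\to\infty}\frac1nH_\lambda\big(\PP^n(\omega_1)\,\big|\,\omega_r,\ r<1\big).
\end{equation}
By subadditivity the limit is an infimum. Let $h(\mu)$ be the entropy of $a_1$ for a flow-invariant probability measure $\mu$ on $X$. It is standard that $h(\mu)\leq Q=h(m_X)$ (cf. \cite{MT}). The \emph{entropy at infinity} $h_\infty$ is the supremum of $\limsup h(\mu_j)$ over all sequences of such measures with $\mu_j\to\delta_\infty$. Put
\[
\hh(\lambda)=h^-(\lambda)+h_\infty\,\lambda(\omega_1=\infty).
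\]
Finally, let $\omega(u,t)=(a_{rt}ux_0)_{r\in\Lambda}$, and let $\GG(\lambda)$ be the set of $u\in U$ for which $\frac1T\int_0^T\delta_{\omega(u,t)}\,dt\to\lambda$.

\begin{theorem}[Generic points]\label{thm:generic}
For every $\lambda\in\MM$, the set $\GG(\lambda)$ is nonempty and $\dim_H\GG(\lambda)=\hh(\lambda)$. Moreover, $\hh$ is upper semicontinuous on $\MM$.
\end{theorem}

\begin{theorem}[Level sets]\label{thm:level}
Write $\lambda(F)=\int F(\omega_{p_1},\dots,\omega_{p_\ell})\,d\lambda$.
\begin{enumerate}
\item The set $E(\alpha)$ is nonempty if and only if $\alpha=\lambda(F)$ for some $\lambda\in\MM$. In that case
\[
\dim_HE(\alpha)=\max\{\hh(\lambda):\lambda\in\MM,\ \lambda(F)=\alpha\}.
\]
\item For these $\alpha$, we have $\dim_HE(\alpha)=\inf_{\theta\in\mathbb R^k}\{\Phi(\theta)-\theta\cdot\alpha\}$, where $\Phi(\theta)=\max_{\lambda\in\MM}\{\hh(\lambda)+\theta\cdot\lambda(F)\}$.
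\item If the speeds are $1$ and $q$, then for these $\alpha$
\[
\dim_HE(\alpha)=\max_\mu\{h_\mu(y\,|\,x)+h_\infty\,\mu(y=\infty)\}.
\]
Here $\mu$ runs over the laws of pairs $(x,y)\in\hat X^2$ that are invariant under $a_t\times a_{qt}$, have equal marginals, and satisfy $\int F\,d\mu=\alpha$, and $h_\mu(y\,|\,x)=\sup_\PP\lim\frac1nH_\mu(\PP^n(y)\,|\,x)$.
\end{enumerate}
\end{theorem}

We remark that the maximum in (3) is attained by a Markov chain along $q^{\mathbb Z}$, which is the counterpart of the optimal measure in Theorem \ref{thm:KPS}. For a single orbit, the role of $h_\infty$ is known from work on escape of mass \cite{EKP,KKLM,ITV} and on the dimension of escaping orbits \cite{KP,DFSU,RV,Mir}. It also appears in Birkhoff spectra of countable Markov maps \cite{Rush}. Our concern is $\ell\geq2$, where the cusp interacts with the arithmetic of the speeds.

For example, let $(a_t)$ be the modular geodesic flow, so that $U=\mathbb R$. The real numbers for which $(a_{p_1t}ux_0,\dots,a_{p_\ell t}ux_0)$ escapes on average in $X^\ell$ have dimension $3/4$ for the speeds $(1,2)$. The dimension is $5/6$ for $(1,2,3)$ and for $(1,2,4)$, and $4/5$ for $(1,2,8)$. We do not treat averages of several different flows, or functions with no limit at infinity. For weighted flows we compute the dimension for $\varrho$, not for the Euclidean metric.

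Two difficulties separate \eqref{eq:level} from the symbolic results quoted above.

\textbf{1}. There is no decomposition into independent chains. Nearby times interact through the flow, and the times $t$ and $p_it$ interact through $F$. We replace the chains by a tiling of almost all of the time axis, in the spirit of Ornstein and Weiss \cite{OW}. We replace the telescoping argument of \cite{KPS,PSSS} by a logarithmic average of entropies. An average over dyadic scales is used in \cite{BLW}, and the dilation invariance of logarithmic averages is familiar from \cite{Tao}.

\textbf{2}. When $X$ is not compact, orbit segments cannot be glued in a uniform time, and an excursion to the cusp may last a positive fraction of the elapsed time. We glue only inside compact sets, using mixing as in \cite{KM}, and we bound the number of excursions directly in terms of $h_\infty$.

Section \ref{sec2} proves Theorem \ref{thm:generic} and Section \ref{sec3} proves Theorem \ref{thm:level}. Section \ref{sec4} applies them to joint escape of mass and to Diophantine approximation.

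\section{Proof of Theorem \ref{thm:generic}}\label{sec2}

Write $|v|=\varrho(v,\mathrm{id})$ and $B_\rho=\{v\in U:|v|\leq\rho\}$. The balls of $U$ are the sets $B_\rho u$, and we normalize their Haar measure to be $\rho^Q$. Fix a right-invariant Riemannian metric on $G$. Let $O_\delta$ be its open $\delta$-ball about the identity, and let $d_X$ be the induced metric on $X$. Thus $d_X(gx,x)<\delta$ for $g\in O_\delta$. The inclusion of $(X,d_X)$ in $\hat X$ is uniformly continuous.

Let $\mathfrak p$ be the sum of the eigenspaces of $\operatorname{ad}\mathsf a$ with nonpositive eigenvalue, with a Euclidean norm making them orthogonal. Put $P_\rho=\exp\{Y\in\mathfrak p:\|Y\|\leq\rho\}$. Then
\[
a_tB_\rho a_{-t}=B_{e^t\rho},\qquad a_tP_\rho a_{-t}\subset P_\rho\quad(t\geq0).
\]
The sets $P_\rho B_\rho$ and $B_\rho P_\rho$ are neighbourhoods of the identity which shrink to it as $\rho\to0$.

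We recall two standard facts (see \cite[Theorem 8.17]{Mat} and \cite{How} for the second).

\begin{lemma}[Billingsley and Frostman]\label{lem:BF}
Let $E\subset U$ be a Borel set.
\begin{enumerate}
\item If $\nu$ is a probability measure on $E$ and $\liminf_{\rho\to0}\log\nu(B_\rho u)/\log\rho\geq s$ for $\nu$-a.e. $u$, then $\dim_HE\geq s$.
\item If $\dim_HE>s>0$, there is a probability measure $\nu$ on a compact subset of $E$ with $\nu(B_\rho u)\leq C\rho^s$ for all $u$ and $\rho$.
\end{enumerate}
\end{lemma}

The next lemma glues orbit segments whose endpoints lie in compact sets. The segments themselves may go deep into the cusp.

\begin{lemma}[Shadowing]\label{lem:shadow}
For each compact $K\subset X$ and $\delta>0$ there is $\tau(K,\delta)\geq1$ with the following property. For $i\geq1$, let $n_i\geq0$, let $y_i$ and $a_{n_i}y_i$ lie in a compact set $K_i$, and put $\tau_i=\tau(K_i,\delta_i)$. Suppose that the intervals $[t_i-\tau_i,t_i+n_i+\tau_i]\subset[0,\infty)$ are in increasing order and have disjoint interiors. Then there are $u\in B_1$ and $g_i\in G$ such that
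\[
a_{t_i}ux_0=g_iy_i,\qquad a_tg_ia_{-t}\in O_{\delta_i}\quad(0\leq t\leq n_i).
\]
If each $y_i$ ranges over a finite set and the other data are fixed, then $u$ can be chosen to depend continuously on $(y_i)$.
\end{lemma}

\begin{proof}
We first show that for compact $K'$ and $\rho>0$ there is $\tau_0$ such that
\begin{equation}\label{eq:connect}
a_tB_\rho x\cap P_\rho y\neq\emptyset\qquad(x,y\in K',\ t\geq\tau_0).
\end{equation}
Take $\eta\leq\rho/2$ with $P_\eta P_\eta B_\eta\subset B_{\rho/2}P_\rho$. Cover $K'$ by finitely many nonempty open sets $W$ such that $W\subset P_\eta B_\eta z$ for all $z\in W$. By mixing, $a_tW$ meets $W'$ for any two of them and all $t\geq\tau_0$. Hence $a_tv_1x\in P_\eta P_\eta B_\eta y$ for some $v_1\in B_\eta$. Write $a_tv_1x=v_2py$ with $v_2\in B_{\rho/2}$ and $p\in P_\rho$. Then $v=(a_{-t}v_2^{-1}a_t)v_1\in B_\rho$ satisfies $a_tvx=py$.

Given $K$ and $\delta$, choose $\rho\leq1/2$ with $B_{2\rho}P_\rho\subset O_\delta$. Take $\tau_0$ for $K'=P_1(K\cup\{x_0\})$ and put $\tau(K,\delta)=\max\{\tau_0,1,\log(1/\rho)\}$. Let $\rho_i$ correspond to $\delta_i$, and set $s_i=t_i+n_i$, $b_0=0$ and $b_i=s_i+\tau_i$.

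Start from $u=\mathrm{id}$. A \emph{correction by $v$ at time $s$} replaces $u$ by $(a_{-s}va_s)u$, which moves $u$ by $|v|e^{-s}$. By \eqref{eq:connect}, a correction by an element of $B_{\rho_i}$ at time $b_{i-1}$ achieves $a_{t_i}ux_0\in P_{\rho_i}y_i$. Then $a_{s_i}ux_0\in P_{\rho_i}K_i$, so another such correction at time $s_i$ achieves $a_{b_i}ux_0\in P_{\rho_i}x_0$. We continue inductively, fixing one choice for each finite history.

The correction times are at least $1$ apart. So the process converges to some $u\in B_1$, and the corrections from time $s_i$ on move the point by at most $(\rho_i+e^{-\tau_i})e^{-s_i}\leq2\rho_ie^{-s_i}$. Thus we may take $g_i\in B_{2\rho_ie^{-n_i}}P_{\rho_i}$.
\end{proof}

\begin{lemma}[Excursions]\label{lem:cusp}
Suppose that $X$ is not compact.
\begin{enumerate}
\item There are flow-invariant probability measures $\mu_j\to\delta_\infty$. Hence $0\leq h_\infty\leq Q$.
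\item For each $\beta>h_\infty$ there is a compact set $K_0$ with the following property. For each compact $K$ there is $C$ such that, for $x\in K$ and integers $n\geq1$, the set
\[
\{v\in B_1:a_jvx\notin K_0\text{ for }j=1,\dots,n\}
\]
is covered by $Ce^{\beta n}$ balls of radius $e^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For compact $K$ with nonempty interior, let $Z_n(K)$ be the set of points of $K$ whose first return to $K$ under $a_1$ occurs at time $n$. Since $a_1$ is ergodic and $X$ is unbounded, $m_X(Z_n(K))>0$ for infinitely many $n$. Fix $K$ and such an $n$, and write $Z=Z_n(K)$.

(i) \emph{Gluing excursions.} Choose $\delta\leq1$ so that $g\mapsto gy$ is injective on $O_{3\delta}$ for all $y\in B_1K$, and so that $O_{3\delta}$ contains no $v\in U$ with $|v|=1$. Choose $\rho\leq1/2$ with $B_\rho\subset O_\delta$, and let $\tau=\tau(K,\delta)$. These constants do not depend on $n$.

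By Fubini's theorem there is $y\in B_1K$ for which $\{v\in B_\rho:vy\in Z\}$ has measure at least $\rho^Qm_X(Z)$. This set contains a nonempty finite subset $V$, with mutual distances greater than $e^{-n}$, such that
\[
\#V\geq\rho^Qm_X(Z)e^{Qn}.
\]
Apply Lemma \ref{lem:shadow} with $n_i=n$, $t_i=\tau+(i-1)(n+2\tau)$ and arbitrary $y_i\in Vy$.

Let $u,u'$ come from two sequences with $y_i=vy$ and $y_i'=v'y$, where $v\neq v'$. We claim that $\varrho(u,u')>\rho e^{-t_i-n}$. Otherwise $w=a_{t_i}u'u^{-1}a_{-t_i}$ lies in $B_{\rho e^{-n}}$, and $wg_ivy=g_i'v'y$. By injectivity, $v'v^{-1}=(g_i')^{-1}wg_i$. So $a_tv'v^{-1}a_{-t}\in O_{3\delta}$ for $0\leq t\leq n$. But the norm of this element of $U$ is at most $1$ for $t=0$ and greater than $1$ for $t=n$. It equals $1$ at some time, contrary to the choice of $\delta$.

(ii) \emph{An invariant measure.} Let $Y$ be the closure of the union of the forward orbits of all the points $ux_0$. It is compact and forward invariant. Take $\epsilon\leq\rho$ so small that $vx\neq x$ for $x\in Y$ and $0<|v|\leq3\epsilon$. Then $d_X(vx,x)$ is bounded below for $x\in Y$ and $\epsilon\leq|v|\leq3\epsilon$.

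By (i), there are $(\#V)^i$ points $u$ with mutual distances greater than $\rho e^{-t_i-n}$. A proportion of them that does not depend on $i$ lies in one ball of radius $\epsilon/2$. For any two of these, $e^j\varrho(u,u')\in[\epsilon,3\epsilon]$ for some integer $0\leq j\leq t_i+n+1$. Hence the topological entropy of $a_1$ on $Y$ is at least $\log\#V/(n+2\tau)$. The variational principle gives a flow-invariant probability measure $\mu$ on $Y$ with
\begin{equation}\label{eq:entV}
h(\mu)\geq\frac{\log\#V}{n+2\tau}-\frac1n.
\end{equation}

Let $W$ be an open set with $a_tO_1W\subset K$ for $|t|\leq1$. If $0\leq t\leq n$ and $a_{t_i+t}ux_0\in W$, then $a_{\lfloor t\rfloor}y_i\in K$, so $t<1$ or $t=n$. Hence each of our orbits spends time at most $2\tau+1$ in $W$ during any interval of length $n+2\tau$. As $W$ is open, the same holds for all orbits in $Y$. Therefore
\begin{equation}\label{eq:massW}
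\mu(W)\leq\frac{2\tau+1}{n+2\tau}.
\end{equation}
Letting $n\to\infty$ and then letting $K$ exhaust $X$ proves (1).

(iii) \emph{Counting.} Part (2) is trivial if $\beta\geq Q$, so let $h_\infty<\beta<Q$. Suppose that for every $K$ we had $m_X(Z_n(K))\geq e^{(\beta-Q)n}$ for infinitely many $n$. Then \eqref{eq:entV} and \eqref{eq:massW} would give $h_\infty\geq\beta$. So there is $K_1$ with $m_X(Z_n(K_1))\leq C'e^{(\beta-Q)n}$ for all $n$.

Let $N_n=\{x:a_jx\notin K_1\text{ for }j=1,\dots,n\}$. Decomposing according to the last visit to $K_1$ at a time $-i\leq0$ and the next visit, we get
\[
m_X(N_n)\leq\sum_{i\geq0}\sum_{n'>n+i}m_X(Z_{n'}(K_1))\leq C''e^{(\beta-Q)n}.
\]

Put $K_0=\overline{O_1K_1}$. Given $K$, choose $\rho<1/2$ such that $P_\rho B_\rho\subset O_1$ and $(p,v)\mapsto pvx$ is injective on $P_\rho\times B_{2\rho}$ for all $x\in B_1K$. Since $B_1$ is covered by finitely many balls of radius $\rho$, it suffices to treat $v\in B_\rho$ and $x\in B_1K$. Take a maximal $e^{-n}$-separated subset of the set to be covered. For its points $v$, the sets $P_\rho B_{\rho e^{-n}}vx$ are disjoint and lie in $N_n$. Each has measure at least $ce^{-Qn}$, with $c>0$ independent of $n$ and $x$. Hence there are at most $(C''/c)e^{\beta n}$ of them.
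\end{proof}

We now tile the time axis. Let $\gamma_1,\dots,\gamma_d$ be a basis of the free abelian group $\Lambda$. For $j\geq3$ put
\[
\Lambda_j=\{\gamma_1^{n_1}\cdots\gamma_d^{n_d}:0\leq n_i<j\}.
\]
Given lengths $L_j'>0$, a \emph{tile of level $j$} is a family of intervals $(rI)_{r\in\Lambda_j}$, where $I\subset(0,\infty)$ is a half-open interval of length $L_j'$. For finite $\Sigma\subset\Lambda$, we call $rI$ \emph{$\Sigma$-interior} if $r\Sigma\subset\Lambda_j$.

\begin{lemma}[Tiling]\label{lem:tile}
For any numbers $L_j'>0$ and $T_j$, there is a family of tiles with the following properties.
\begin{enumerate}
\item All the intervals are disjoint. There are finitely many tiles of level $j$, and they lie in $[T_j,\infty)$.
\item For each finite $\Sigma\subset\Lambda$, the union of the $\Sigma$-interior intervals has density one in $[0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
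For $\xi\geq1$ and a Borel set $A\subset\mathbb R/\mathbb Z$, summing over the periods of $\xi\log t$ gives
\begin{equation}\label{eq:logarc}
\Leb\{0<t\leq T:\xi\log t\in A\}\leq2\Leb(A)\,T.
\end{equation}

(i) \emph{One level.} The numbers $\log\gamma_i$ are linearly independent over $\mathbb Q$. By Kronecker's theorem there is $\xi_j\geq1$ such that, for each $r=\prod\gamma_i^{n_i}\in\Lambda_j$, the number $\xi_j\log r$ is within $j^{-d-1}$ of $\sum_in_ij^{-i}$ modulo $1$. These sums run through all multiples of $j^{-d}$ in $\mathbb R/\mathbb Z$. So the translates of the arc $J=(j^{-d-1},j^{-d}-j^{-d-1})$ by $\xi_j\log r$, $r\in\Lambda_j$, are disjoint and have total length $1-2/j$.

The set $\{t\geq1:\xi_j\log t\in J\}$ consists of intervals of geometrically growing length. Pack it with intervals $I$ of length $L_j'$, leaving measure $O_j(\log T)$ in $[1,T]$. The resulting tiles have disjoint intervals, and we call them the $j$th \emph{pattern}. A proportion $1-O_\Sigma(1/j)$ of the $r\in\Lambda_j$ satisfy $r\Sigma\subset\Lambda_j$. By \eqref{eq:logarc}, the $\Sigma$-interior intervals of the $j$th pattern cover $[0,T]$ up to measure
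\begin{equation}\label{eq:pattern}
O_\Sigma(T/j)+O_j(\log T).
\end{equation}
The second constant does not depend on $\Sigma$.

(ii) \emph{Changing the level.} An abrupt change of pattern would cut a positive proportion of the tiles, so we make the change in $j$ stages. Choose $\zeta_j\geq1$ such that $\zeta_j\log(r/r')$ is within $j^{-2}/2$ of an integer for all $r,r'\in\Lambda_j$. Choose numbers $A_{j,i}\geq T_j$, $1\leq i\leq j$, increasing sufficiently fast in the lexicographic order. Put
\[
V_j=\bigcup_{i=1}^j\left\{t\geq A_{j,i}:\zeta_j\log t\in\left[\tfrac{i-1}j,\tfrac ij\right)\bmod1\right\}.
\]
Then $[A_{j,j},\infty)\subset V_j\subset[A_{j,1},\infty)$, so $V_{j+1}\subset V_j$. Keep those tiles of the $j$th pattern that lie in $V_j\setminus V_{j+1}$. Property (1) is clear.

Let $t$ belong to a tile of pattern $j-1$ or $j$ that meets both $V_j$ and its complement. As $A_{j,1}$ is large, $\zeta_j\log(\cdot)$ varies by at most $j^{-2}$ modulo $1$ on this tile. Also, any two points of the tile have ratio at most $R_j=2\max\Lambda_j/\min\Lambda_j$. Thus one of two things happens. Either $\zeta_j\log t$ is within $j^{-2}$ of a multiple of $1/j$, or, for some $i$, it lies in the $i$th arc and $A_{j,i}/R_j\leq t\leq R_jA_{j,i}$. If $A_{j,i+1}\geq2R_j^2A_{j,i}$, then \eqref{eq:logarc} shows that these $t$ have measure $O(T/j)$ in $[0,T]$, for every $T$.

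Now let $A_{j,1}\leq T<A_{j+1,1}$. Every $t\in[A_{j-1,j-1},T]$ lies in $V_{j-1}\setminus V_j$ or in $V_j\setminus V_{j+1}$. By the rapid growth, both $A_{j-1,j-1}$ and the logarithmic terms in \eqref{eq:pattern} for the levels $j-1$ and $j$ are at most $T/j$. So the $\Sigma$-interior intervals of the kept tiles cover $[0,T]$ up to measure $O_\Sigma(T/j)$.
\end{proof}

\begin{proposition}[Lower bound]\label{prop:lower}
Let $\lambda_j\to\lambda$ in $\MM$. Then $\GG(\lambda)$ is nonempty and $\dim_H\GG(\lambda)\geq\limsup_j\hh(\lambda_j)$.
\end{proposition}

\begin{proof}
Fix $s<s'<\limsup\hh(\lambda_j)$. After passing to a subsequence, $\hh(\lambda_j)>s'$ for all $j$.

(i) \emph{Filling the cusp.} By Lemma \ref{lem:cusp} and a diagonal argument, there are $\mu_i\to\delta_\infty$ with $h(\mu_i)\to h_\infty$. Let $\omega$ have law $\lambda_j$. Let $z_r$, $r\in\Lambda$, be independent of each other and of $\omega$, with law $\mu_i$. Put $\tilde\omega_r=z_r$ if $\omega_r=\infty$, and $\tilde\omega_r=\omega_r$ otherwise. The law of $\tilde\omega$ belongs to $\MM$ and tends to $\lambda_j$ as $i\to\infty$.

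Conditioning on all $\omega_r,z_r$ with $r<1$ and on whether $\omega_1=\infty$ gives
\begin{multline*}
H(\PP^n(\tilde\omega_1)\,|\,\tilde\omega_r,\ r<1)\geq H(\PP^n(\omega_1)\,|\,\omega_r,\ r<1)-\log2\\
+\lambda_j(\omega_1=\infty)H_{\mu_i}(\PP^n).
\end{multline*}
So for large $i$ the law of $\tilde\omega$ has $h^->s'$. We may therefore assume that $\lambda_j(X^\Lambda)=1$ and $h^-(\lambda_j)>s'$.

(ii) \emph{Finite codes.} In this step $\omega$ has law $\lambda_j$. Partitions with null boundary suffice in \eqref{eq:hminus}. Using also invariance under the $\sigma_c$, we find such a partition $\PP_j$ with
\[
H(\PP_j^n(\omega_r)\,|\,\omega_{r'},\ r'<r)\geq s'n\qquad(n\geq1,\ r\in\Lambda).
\]

Take a compact set $K_j$ with $\lambda_j(\omega_1\notin K_j)\leq1/j$, and $0<\eta_j\leq1/j$. For real $n>0$ put $d_n(y,y')=\max_{0\leq t\leq n}d_X(a_ty,a_ty')$. Let $Y_j(n)$ be a maximal subset of $K_j\cap a_{-n}K_j$ whose points have mutual $d_n$-distances greater than $\eta_j$. It is finite and nonempty. Choose a Borel map $c_n:X\to Y_j(n)$ with $d_n(y,c_n(y))\leq\eta_j$ for $y\in K_j\cap a_{-n}K_j$.

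For each integer $0\leq i\leq n$, the points $a_i\omega_r$ and $a_ic_n(\omega_r)$ lie in different atoms of $\PP_j$ with probability at most
\[
2\lambda_j(\omega_1\notin K_j)+\lambda_j\big(d_X(\omega_1,\partial\PP_j)\leq\eta_j\big).
\]
If $K_j$ is large and $\eta_j$ is small, Fano's inequality therefore gives
\[
H\big(\PP_j^{\lceil n\rceil}(\omega_r)\,\big|\,c_n(\omega_r)\big)\leq(s'-s)\lceil n\rceil
\]
for all $n$. Since entropy is nonnegative, we conclude that
\begin{equation}\label{eq:code}
H(c_n(\omega_r)\,|\,\omega_{r'},\ r'<r)\geq sn\qquad(n>0,\ r\in\Lambda).
\end{equation}

(iii) \emph{A random point.} Put $\delta_j=\eta_j/4$, and choose $\rho_j$ with $B_{\rho_j}\subset O_{\delta_j}$. Choose $L_j\geq j\,\tau(K_j,\delta_j)/\min\Lambda_j$ and put $L_j'=(1+2/j)L_j$. Let $M_j\geq j$ be an upper bound for the following three quantities: the total length of a tile of level $j$; $\log(1/\rho_j)$; and minus the logarithm of the smallest positive probability of a value of $(c_{rL_j}(\omega_r))_{r\in\Lambda_j}$. Apply Lemma \ref{lem:tile} with $T_j=M_j^{10}$.

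For a tile of level $j$, write $I=[b-L_j/j,\,b+L_j+L_j/j)$, and call the intervals $r[b,b+L_j]$ its \emph{pieces}. Independently for each tile, sample $\omega$ with law $\lambda_j$, and attach the codeword $c_{rL_j}(\omega_r)$ to the piece $r[b,b+L_j]$. List all pieces in increasing order as $[t_i,t_i+n_i]$, with codewords $y_i$. Each piece has margins of length at least $\tau(K_j,\delta_j)$ inside its interval. So Lemma \ref{lem:shadow} gives a random point $u$. Let $\nu$ be its law.

At most $T+1$ tiles meet $[0,T]$, and each of them has $M_j\leq T^{1/10}$. Consider, for each integer $T$, a sum over these tiles whose term for a tile of level $j$ depends only on the sample of that tile and is $O(M_j)$. By Hoeffding's inequality, the sum deviates from its mean by more than $\epsilon T$ with probability $O(\exp(-c\epsilon^2T^{4/5}))$. By the Borel--Cantelli lemma,
\begin{equation}\label{eq:LLN}
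\text{such a sum equals its mean plus }o(T)\text{ almost surely.}
\end{equation}

(iv) \emph{The point is generic.} Let $f\in C(\Omega)$ depend only on the coordinates in a finite set $\Sigma$. The times $t=r(b+\theta)$ with $0\leq\theta\leq L_j$ and $r\Sigma\subset\Lambda_j$ have density one, and their level $j$ tends to infinity with $t$. For such $t$ and $c\in\Sigma$, the time $ct$ lies in the piece of the same tile indexed by $cr$, at distance $cr\theta$ from its left end. If $\omega$ is the sample of that tile, then
\[
d_X(a_{ct}ux_0,\ a_{cr\theta}\omega_{cr})\leq\delta_j+\eta_j\qquad(c\in\Sigma),
\]
outside an event that depends only on $\omega$ and has probability at most $2\#\Sigma/j$.

Since $a_{cr\theta}\omega_{cr}=(\sigma_r\phi_\theta\omega)_c$, outside this event we have
\[
f(\omega(u,t))=f(\sigma_r\phi_\theta\omega)+o(1)\qquad(j\to\infty).
\]
The first term on the right has mean $\int f\,d\lambda_j$, which tends to $\int f\,d\lambda$. Apply \eqref{eq:LLN} to the time integrals of this term and of the indicator of the exceptional event. We obtain $\frac1T\int_0^Tf(\omega(u,t))\,dt\to\int f\,d\lambda$ almost surely. Taking a countable dense set of such $f$ shows that $\nu(\GG(\lambda))=1$.

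(v) \emph{Local dimension.} Put $\iota_i=-\log\mathbb P(y_i\,|\,y_1,\dots,y_{i-1})$. By independence, only the earlier codewords of the same tile matter in this conditional probability. If the piece is indexed by $r$, these are functions of the $\omega_{r'}$ with $r'<r$. So \eqref{eq:code} gives $\mathbb E\iota_i\geq sn_i$. The sum of the $\iota_i$ over any initial segment of the pieces of one tile lies in $[0,M_j]$. As the pieces have density one and $n_i=o(t_i)$, \eqref{eq:LLN} gives almost surely
\[
\sum_{t_i+n_i\leq T}\iota_i\geq sT-o(T).
\]

Suppose that another sequence of codewords $(y_i')$ produces a point $u'$ with $\varrho(u,u')\leq\exp(-T-T^{1/10})$. On a piece of level $j$ ending by time $T$, we have $a_tu'x_0\in B_{\rho_j}a_tux_0$. Hence $d_{n_i}(y_i,y_i')\leq3\delta_j<\eta_j$, and so $y_i=y_i'$. Therefore, for $\nu$-a.e. $u$,
\[
\nu\big(B_{\exp(-T-T^{1/10})}u\big)\leq\exp(-sT+o(T)).
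\]
Lemma \ref{lem:BF} gives $\dim_H\GG(\lambda)\geq s$.
\end{proof}

\begin{proposition}[Upper bound]\label{prop:upper}
Let $s\geq0$, and let $\nu$ be a compactly supported probability measure on $U$ with $\nu(B_\rho u)\leq C\rho^s$ for all $u$ and $\rho$. Then every limit point $\lambda$, as $T\to\infty$, of
\[
\lambda_T=\frac1{\log T}\int_1^T\int\delta_{\omega(u,t)}\,d\nu(u)\,\frac{dt}t
\]
belongs to $\MM$ and satisfies $\hh(\lambda)\geq s$.
\end{proposition}

\begin{proof}
We have $\phi_\theta\omega(u,t)=\omega(u,t+\theta)$ and $\sigma_c\omega(u,t)=\omega(u,ct)$. Logarithmic averages are asymptotically invariant under translations and dilations, so $\lambda\in\MM$. From now on, logarithmic averages are taken along a sequence with $\lambda_T\to\lambda$.

Let $\DD_0$ be a Borel partition of $U$ into Voronoi cells of a maximal $1$-separated set, and put $\DD_t=a_{-t}\DD_0a_t$. Each atom of $\DD_t$ has diameter at most $2e^{-t}$ and contains a ball of radius $e^{-t}/3$. So a set of diameter $O(e^{-t})$ meets $O(1)$ atoms, and
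\begin{equation}\label{eq:frost}
H_\nu(\DD_t)\geq st-O(1).
\end{equation}
Let $M$ be such that every subset of $U$ of diameter at most $3\rho$ splits into $M$ sets of diameter at most $\rho$. It depends only on $(U,\varrho)$.

(i) \emph{Names.} Fix $\epsilon>0$, put $\beta=h_\infty+\epsilon$, and take $K_0$ from Lemma \ref{lem:cusp}. Choose a bounded open set $W\subset X$ containing $K_0$ and all $a_\theta ux_0$ with $0\leq\theta\leq1$ and $u\in\operatorname{supp}\nu$, such that
\[
\lambda(\omega_1\in\partial W)=0,\qquad\lambda(\omega_1\in X\setminus W)<\epsilon.
\]
If $X$ is compact, take $W=X$ and $\beta=0$. Choose $\rho,\delta>0$ such that $d_X(vx,x)\geq\delta$ for $x\in\overline W$ and $\rho\leq|v|\leq3\rho$. Let $\PP$ consist of $\hat X\setminus W$ and finitely many subsets of $W$ of diameter less than $\delta$, all with null boundary for the law of $\omega_1$.

Fix an integer $L\geq1$. The \emph{name} of $u$ on the block $[t,t+L)$ is $N_t(u)=\PP^L(a_tux_0)$. Let $b_t(u)$ be the number of integers $0\leq j<L$ with $a_{t+j}ux_0\notin W$. Call the block \emph{deep} if $b_t(u)=L$. There are constants $C_1,C_2\geq1$, independent of $t$ and $L$, for which the following hold.

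\smallskip
(A) The points of an atom of $\DD_t$ with a given name $N_t$ meet at most $C_1M^{b_t}$ atoms of $\DD_{t+L}$.

(B) Consider the points of an atom of $\DD_t$ whose $q$ consecutive blocks starting at $t$ are deep, and whose orbit visits $W$ at one of the times $t-1,\dots,t-L$. They meet at most $C_2Le^{\beta(q+1)L}$ atoms of $\DD_{t+qL}$.
\smallskip

For (A), first split the points into boundedly many sets of diameter at most $\rho e^{-t}$. Suppose that one of our sets has diameter at most $\rho e^{-t-j+1}$, where $1\leq j<L$. If the name at time $t+j$ is an atom inside $W$, the choice of $\delta$ shows that the diameter is in fact at most $\rho e^{-t-j}$. Otherwise, split the set into $M$ sets of that diameter. Induction on $j$ gives (A).

For (B), fix the time $t'=t-j$ of the last such visit, and one point $u_0$ with this value of $t'$. For any other such point $u$, the element $v=a_{t'}uu_0^{-1}a_{-t'}$ lies in $B_1$. Apply Lemma \ref{lem:cusp}(2) with $x=a_{t'}u_0x_0\in\overline W$ and $n=j+qL-1$, and sum over the $L$ values of $j$.

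(ii) \emph{The entropy inequality.} Fix $\theta\in[1,L+1)$, and consider $N$ consecutive blocks starting at the times $\theta+iL$, $0\leq i<N$. Reveal which of them are deep, at an entropy cost of at most $N\log2$. Given this information, apply the chain rule along the blocks that are not deep and the maximal runs of deep blocks.

For a block that is not deep, first reveal its name and then use (A). For a run, use (B). The visit required in (B) occurs in the preceding block, or at time $\theta-\lfloor\theta\rfloor$ if the run is initial. Every run other than an initial one follows a block that is not deep. Since conditioning does not increase entropy, we obtain
\[
H_\nu(\DD_{\theta+NL})\leq\sum_{i=0}^{N-1}J(\theta+iL)+O_L(1),
\]
where
\begin{align*}
J(t)={}&H_\nu(N_t\,|\,\DD_t)+\beta L\,\nu(b_t=L)+\beta L\,\nu(b_t<L,\ b_{t+L}=L)\\
&+\log M\int_{\{b_t<L\}}b_t\,d\nu+\log(2C_1C_2L).
\end{align*}

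The function $J$ is bounded. Use \eqref{eq:frost} and integrate over $\theta$ to get $\int_1^TJ(t)\,dt\geq sLT-O_L(1)$ for all $T$. Integration by parts then gives
\begin{equation}\label{eq:logJ}
\int_1^TJ(t)\,\frac{dt}t\geq sL\log T-O_L(1).
\end{equation}

(iii) \emph{Passing to the limit.} The events involving $b_t$ and $b_{t+L}$ correspond to subsets of $\Omega$ with $\lambda$-null boundary. So their logarithmic averages converge to their $\lambda$-measures. On a block that is not deep we have $\omega_1\neq\infty$. Hence the second, third and fourth terms of $J$ have logarithmic averages at most
\[
\beta L\big(\lambda(\omega_1=\infty)+\epsilon\big),\qquad\beta L\epsilon,\qquad L\epsilon\log M,
\]
respectively.

For the first term, let $\mathcal R$ be a finite partition of $\Omega$ with $\lambda$-null boundary, depending on finitely many coordinates $r<1$. Put $R_t(u)=\mathcal R(\omega(u,t))$. Then
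\[
H_\nu(N_t\,|\,\DD_t)\leq H_\nu(N_t\,|\,R_t)+H_\nu(R_t\,|\,\DD_t).
\]
As $u$ ranges over an atom of $\DD_t$, the point $a_{rt}ux_0$ moves by elements of $B_{2e^{-(1-r)t}}$. So its variation tends to zero uniformly. Thus $R_t(u)$ differs from its value at a chosen point of the atom only when $\omega(u,t)$ is within $o(1)$ of another atom of $\mathcal R$. The probability of this event has logarithmic average zero. By Fano's inequality, so has $H_\nu(R_t\,|\,\DD_t)$.

Conditional entropy is concave in the measure. Therefore the logarithmic average of $H_\nu(N_t\,|\,R_t)$ up to time $T$ is at most $H_{\lambda_T}(\PP^L(\omega_1)\,|\,\mathcal R)$, which tends to $H_\lambda(\PP^L(\omega_1)\,|\,\mathcal R)$. Let $\mathcal R$ increase to the $\sigma$-algebra generated by the coordinates $r<1$. By \eqref{eq:logJ},
\begin{align*}
s\leq{}&\frac1LH_\lambda\big(\PP^L(\omega_1)\,\big|\,\omega_r,\ r<1\big)+\beta\big(\lambda(\omega_1=\infty)+2\epsilon\big)\\
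&+\epsilon\log M+\frac{\log(2C_1C_2L)}L.
\end{align*}
Letting $L\to\infty$ and then $\epsilon\to0$ gives $s\leq\hh(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Proposition \ref{prop:lower} with $\lambda_j=\lambda$ shows that $\GG(\lambda)$ is nonempty and has dimension at least $\hh(\lambda)$. Conversely, let $0<s<\dim_H\GG(\lambda)$, and take $\nu$ from Lemma \ref{lem:BF}(2). Ces\`aro convergence implies logarithmic convergence, so $\lambda_T\to\lambda$ by dominated convergence. Proposition \ref{prop:upper} gives $s\leq\hh(\lambda)$.

Finally, if $\lambda_j\to\lambda$, then Proposition \ref{prop:lower} gives $\limsup\hh(\lambda_j)\leq\dim_H\GG(\lambda)=\hh(\lambda)$.
\end{proof}

\section{Proof of Theorem \ref{thm:level}}\label{sec3}

\begin{proof}[Proof of Theorem \ref{thm:level}]
\textbf{(1)} If $\lambda(F)=\alpha$, then $\GG(\lambda)\subset E(\alpha)$. By Theorem \ref{thm:generic}, $E(\alpha)$ is nonempty and has dimension at least $\hh(\lambda)$.

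Conversely, let $\nu$ be a probability measure carried by $E(\alpha)$. Then every limit point $\lambda$ of the measures $\lambda_T$ satisfies $\lambda(F)=\alpha$. Taking a point mass for $\nu$ and $s=0$ in Proposition \ref{prop:upper}, we see that such a $\lambda\in\MM$ exists whenever $E(\alpha)$ is nonempty. If $0<s<\dim_HE(\alpha)$, we take $\nu$ from Lemma \ref{lem:BF}(2) and obtain in addition $\hh(\lambda)\geq s$. The supremum is attained because $\hh$ is upper semicontinuous and $\MM$ is compact.

\textbf{(2)} Conditional entropy is concave in the measure, and the supremum in \eqref{eq:hminus} is a limit under refinement of partitions. Hence $\hh$ is concave. By (1) and upper semicontinuity, $\alpha\mapsto\dim_HE(\alpha)$ is concave and upper semicontinuous on the compact convex set $\{\lambda(F):\lambda\in\MM\}$. Also $\Phi(\theta)=\max_\alpha\{\dim_HE(\alpha)+\theta\cdot\alpha\}$ over this set. The assertion is now the Fenchel--Moreau theorem.

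\textbf{(3)} Here $\Lambda=q^{\mathbb Z}$. For $\lambda\in\MM$, the pairs $(\omega_1,\omega_q)$ and $(\omega_{1/q},\omega_1)$ have the same law $\mu$. This law is invariant under $a_t\times a_{qt}$ and has equal marginals. Dropping the conditioning on $\omega_r$ for $r<1/q$ gives $h^-(\lambda)\leq h_\mu(y\,|\,x)$.

Conversely, given such a $\mu$, let $\lambda$ be the stationary Markov chain indexed by $q^{\mathbb Z}$ whose consecutive pairs have law $\mu$. Its image under $\phi_t$ is a Markov chain with the same laws of consecutive pairs. So $\lambda\in\MM$, and the Markov property gives $h^-(\lambda)=h_\mu(y\,|\,x)$. Now apply (1).
\end{proof}

\section{Joint escape of mass}\label{sec4}

Suppose that $X$ is not compact. Let $\mathcal S(p_1,\dots,p_\ell)$ be the set of $u\in U$ such that, for every compact $K\subset X$,
\[
\lim_{T\to\infty}\frac1T\Leb\{0\leq t\leq T:a_{p_it}ux_0\in K\text{ for all }i\}=0.
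\]
Divergence in a product of homogeneous spaces was studied by Cheung \cite{Che} and by An, Guan, Marnat and Shi \cite{AGMS}, with independent starting points in the factors. Here all factors start from the same point.

Define the \emph{covering density} $\kappa=\kappa(p_1,\dots,p_\ell)$ as follows. It is the minimum of $\mathbb P(1\in S)$ over all random subsets $S\subset\Lambda$ whose law is invariant under multiplication by $\Lambda$ and which almost surely meet $\{p_1,\dots,p_\ell\}$. The minimum exists by compactness.

\begin{theorem}\label{thm:escape}
The following formulas hold.
\begin{enumerate}
\item $\dim_H\mathcal S(p_1,\dots,p_\ell)=Q-\kappa\,(Q-h_\infty)$.
\item Call a real $m\times n$ matrix $A$ \emph{jointly singular on average} if, for every $\epsilon>0$ and all $t$ in a set of density one, there are $i\leq\ell$ and $(\mathbf p,\mathbf q)\in\mathbb Z^m\times\mathbb Z^n$ with
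\[
\|A\mathbf q+\mathbf p\|<\epsilon e^{-p_it/m},\qquad0<\|\mathbf q\|<\epsilon e^{p_it/n}.
\]
These matrices form a set of Euclidean Hausdorff dimension
\[
mn-\kappa\,\frac{mn}{m+n}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{(1)} Let $f\in C(\hat X)$ be positive on $X$ with $f(\infty)=0$, and put $F(x_1,\dots,x_\ell)=\prod_if(x_i)$. Then $\mathcal S(p_1,\dots,p_\ell)=E(0)$. A measure $\lambda\in\MM$ has $\lambda(F)=0$ exactly when the random set $S=\{r:\omega_r=\infty\}$ almost surely meets $\{p_1,\dots,p_\ell\}$.

In that case $\theta=\lambda(\omega_1=\infty)\geq\kappa$. Moreover $h^-(\lambda)$ is at most the entropy of the law of $\omega_1$, which is at most $(1-\theta)Q$. Hence
\[
\hh(\lambda)\leq Q-\theta(Q-h_\infty)\leq Q-\kappa(Q-h_\infty).
\]

Conversely, take an optimal $S$. Put $\omega_r=\infty$ for $r\in S$, and let the other coordinates be independent with law $m_X$. The law $\lambda$ of $\omega$ belongs to $\MM$ and has $\lambda(F)=0$. Conditioning on $S$ shows that $h^-(\lambda)\geq(1-\kappa)Q$. Theorem \ref{thm:level} gives the formula.

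\textbf{(2)} Take $X=\mathrm{SL}_{m+n}(\mathbb R)/\mathrm{SL}_{m+n}(\mathbb Z)$, $x_0=\mathbb Z^{m+n}$ and
\[
a_t=\operatorname{diag}\big(e^{nt/(m+n)}I_m,\ e^{-mt/(m+n)}I_n\big).
\]
This flow is mixing by Moore's theorem. The group $U$ is the space of $m\times n$ matrices with a Euclidean metric, and $Q=mn$. By Mahler's compactness criterion and a linear change of time, the set in question is $\mathcal S(p_1,\dots,p_\ell)$.

For $\ell=1$ we have $\kappa=1$, so (1) shows that $h_\infty$ is the dimension of the set of matrices that are singular on average. This dimension is at most $mn-mn/(m+n)$ by \cite[Theorem 1.1]{KKLM}. For $(m,n)\neq(1,1)$, the smaller set of singular matrices already has this dimension \cite{DFSU}, and for $m=n=1$ equality is proved in \cite{KP}. Hence $Q-h_\infty=mn/(m+n)$, and (1) applies for every $\ell$.
\end{proof}

The union bound gives $\kappa\geq1/\ell$. Equality holds if some homomorphism from $\Lambda$ to a group of order $\ell$ is bijective on the speeds: take for $S$ the preimage of a uniformly chosen element. This covers the speeds $(1,q,\dots,q^{\ell-1})$ for any real $q>1$. It covers $(1,2,3)$, by the map $2^i3^j\mapsto i-j\bmod3$. It also covers $(1,2,\dots,\ell)$ when $\ell+1$ is prime, by reduction modulo $\ell+1$.

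On the other hand, the least density of a set of integers meeting every translate of $\{0,1,3\}$ is $2/5$ \cite{New}, and it is attained by $\{0,1\}+5\mathbb Z$. So $\kappa(1,q,q^3)=2/5$. Taking $m=n=1$ in Theorem \ref{thm:escape} gives the values $3/4$, $5/6$ and $4/5$ stated in the introduction.

\end{document}
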